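# Every finite-dimensional Poisson homogeneous space can be quantized

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof and Kazhdan asked in 1995 which Poisson homogeneous spaces can be quantized. We prove that every Poisson homogeneous space of a finite-dimensional Poisson–Lie group has a deformation quantization equivariant under the quantum group. We also prove that every coisotropic subalgebra of a finite-dimensional complex Lie bialgebra lifts to a coideal subalgebra of its Etingof–Kazhdan quantization. The proof is an induction on pairs of Lagrangian subalgebras, which reduces the problem to the quantization of nilpotent orbits.

## 1. Introduction

Let $G$ be a connected, finite-dimensional, real or complex Poisson–Lie group with Lie bialgebra $(\mathfrak g,\delta)$. A *Poisson homogeneous space* is a Poisson manifold $(X,\pi)$ with a transitive Poisson action of $G$. We put $(af)(x)=\frac{d}{ds}\big|_0 f(e^{-sa}x)$ for $a\in\mathfrak g$, write $\mu$ for multiplication, and fix the sign of $\delta$ so that
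$$a\{f,f'\}-\{af,f'\}-\{f,af'\}=\mu\big(\delta(a)(f\otimes f')\big).$$
Drinfeld [D2] classified these spaces by Lagrangian subalgebras of the double of $\mathfrak g$. The quantization problem is to deform the functions on $X$ to a module algebra over a quantization $U_\hbar(\mathfrak g)$; see [EK2, EKS].

### Previous results

Etingof and Kazhdan [EK2] quantized quotients by Poisson subgroups, and quotients of the double by Lagrangian subgroups. They noted a counterexample for the infinite-dimensional group of symplectomorphisms of the plane, and ended with: "It is an interesting question which Poisson homogeneous spaces can be quantized. At present we are unable to answer this question."

The later existence results that I know concern special classes:

- semisimple orbits, and quotients of simple groups by reductive subgroups of maximal rank [DGS, DO];
- spaces arising from dynamical $r$-matrices and dynamical twists [EE, EEM, KST];
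- spaces on which a quadratic Lie algebra, such as the double, acts with stabilizers coisotropic for its quadratic form [LS2].

For subgroups, Ciccoli and Gavarini [CG] raised the existence question and showed that coisotropy is necessary. The general constructions of quantum homogeneous coordinate rings by Ciccoli, Fioresi and Gavarini [CFG] and by Mouquin [M] take a quantum subgroup as input.

### New results

Fix an even Drinfeld associator $\Phi$ [D1]. Let $U_\hbar(\mathfrak g)$ be the corresponding Etingof–Kazhdan quantization [EK1] of $\mathfrak g$, or of $\mathfrak g\otimes\mathbb C$ if $\mathfrak g$ is real.

**Theorem A.** *Let $X$ be any Poisson homogeneous space of $G$.*

1. *In the real case, $C^\infty(X,\mathbb C)[[\hbar]]$ has a bidifferential star product quantizing $\pi$ for which it is a $U_\hbar(\mathfrak g)$-module algebra. The action is by series of differential operators, and reduces modulo $\hbar$ to the given action.*
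2. *In the complex case, the same holds for a sheaf of algebras on $X$ locally isomorphic to $\mathcal O_X[[\hbar]]$. Its transition maps are series of differential operators congruent to the identity modulo $\hbar$.*

There is no assumption on the structure of $G$, or on the stabilizer, which may be disconnected and non-reductive.

**Theorem B.** *Let $\mathfrak g$ be a finite-dimensional complex Lie bialgebra, and let $\mathfrak h$ be a Lie subalgebra with $\delta(\mathfrak h)\subset\mathfrak h\wedge\mathfrak g$. There is a closed subalgebra $B\subset U_\hbar(\mathfrak g)$ such that*
$$\Delta(B)\subset B\,\hat\otimes\,U_\hbar(\mathfrak g),\qquad B\cap\hbar U_\hbar(\mathfrak g)=\hbar B,\qquad B/\hbar B=U(\mathfrak h).$$

So the necessary condition of [CG] is sufficient.

Mouquin calls a subalgebra $\mathfrak u$ *strongly coisotropic* if $\delta(\mathfrak u)\subset[\mathfrak u,\mathfrak u]\wedge\mathfrak g$. He obtains graded quantizations by assuming a quantum version of this condition. On the formal group, the classical condition is enough. For a character $\zeta$ of $\mathfrak u$, put
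$$\mathcal O^\zeta=\{f\in U(\mathfrak g)^*: f(xv)=\zeta(x)f(v)\text{ for all }x\in\mathfrak u,\ v\in U(\mathfrak g)\}.$$

**Corollary C.** *If $\mathfrak u$ is strongly coisotropic, the spaces $\mathcal O^\zeta$ have flat deformations to $U_\hbar(\mathfrak g)$-submodules $\mathcal O_\hbar^\zeta\subset U_\hbar(\mathfrak g)^*$ with $\mathcal O_\hbar^\zeta\mathcal O_\hbar^{\zeta'}\subset\mathcal O_\hbar^{\zeta+\zeta'}$.*

The action is allowed to deform, and we do not impose the first-order normalization of the coaction used in [EK2]. We make no claim about uniqueness, $*$-structures or convergence in $\hbar$.

### Method

Both theorems follow from Theorem 3.2, a statement about an arbitrary pair of Lagrangian subalgebras of a quadratic Lie algebra. Section 3 gives three ways to construct quantizations of such pairs. Section 4 shows that they reduce the problem to coadjoint orbits and twisted conjugacy classes of semisimple groups. This step is in the spirit of Duflo's inductive orbit method [Du]. Section 5 treats these two cases using the canonical quantizations of nilpotent orbits [Lo, LMM]. Section 6 deduces the theorems.

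## 2. Algebras in the Drinfeld category

### 2.1 Flatness

Let $R=\mathbb C[[\hbar]]$. Unless stated otherwise, $R$-modules are pseudocompact, that is, inverse limits of modules of finite length. Maps are continuous, submodules are closed, and tensor products are completed. A module $M$ is *flat* if it has no $\hbar$-torsion. Its *reduction* is $M/\hbar M$.

A map with surjective reduction is surjective. A map of flat modules with injective reduction is injective and has flat cokernel.

Let $M'\to M\to M''$ be a complex of flat modules with exact reduction. Successive approximation shows that it is exact, that the kernel of the first map reduces onto the kernel of its reduction, and that the cokernel of the second map is flat. Applied to the Chevalley–Eilenberg complex and the bar complex, this gives:

- **(F1)** If a Lie algebra $\mathfrak a$ acts on a flat module $M$ and $H^1(\mathfrak a,M/\hbar)=0$, then $M^{\mathfrak a}$ has reduction $(M/\hbar)^{\mathfrak a}$.
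- **(F2)** If an algebra $A$ and modules $M,N$ over it are $R$-flat, and $\mathrm{Tor}_1^{A/\hbar}(M/\hbar,N/\hbar)=0$, then $M\otimes_AN$ is flat.

By the formal Poincaré lemma, (F1) applies when $M/\hbar$ is the ring of functions on a formal disc with a free $\mathfrak a$-action. The proof of (F2) works equally in the following category.

### 2.2 Lagrangian algebras

Let $\mathfrak d$ be a *quadratic Lie algebra*: a finite-dimensional complex Lie algebra with a nondegenerate invariant symmetric form. Let $t=\sum e_a\otimes e^a$ be the inverse form. We write $\bar{\mathfrak d}$ for $\mathfrak d$ with the opposite form.

The Drinfeld category $\mathcal C(\mathfrak d)$ consists of $R$-modules with a $\mathfrak d$-action. Its associativity constraint is $\Phi(\hbar t_{12},\hbar t_{23})$, and its braiding is $\beta=\mathrm{flip}\circ e^{\hbar t/2}$. Since $\log\Phi$ is an even Lie series, the antipode $S$ of $U(\mathfrak d)$ satisfies
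$$S^{\otimes3}(\Phi)=\Phi^{-1}.\tag{1}$$

For a subalgebra $\mathfrak a\subset\mathfrak d$, let $\mathcal O(\mathfrak d/\mathfrak a)=\mathrm{Coind}_{\mathfrak a}^{\mathfrak d}\mathbb C$ be the ring of functions on the formal homogeneous space. If $\mathfrak a$ is Lagrangian, then $t\in\mathfrak a\otimes\mathfrak d+\mathfrak d\otimes\mathfrak a$. So $\mu\circ t$ vanishes at the origin, and hence everywhere by equivariance. As observed in [EK2], it follows that
$$A_{\mathfrak a}=\mathcal O(\mathfrak d/\mathfrak a)[[\hbar]],$$
with its undeformed product, is a commutative algebra in $\mathcal C(\mathfrak d)$.

Tensor products of algebras in $\mathcal C(\mathfrak d)$ carry the braided product $(\mu\otimes\mu)(1\otimes\beta\otimes1)$, with associators understood.

**Lemma 2.1.** *Let $A,A'$ be commutative algebras in $\mathcal C(\mathfrak d)$, and let $E=A\otimes A'$. A subobject of $E$ which is a left ideal, or an $(A,A')$-subbimodule, is a two-sided ideal. The elements of $E^{\mathfrak d}$ are central.*

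*Proof.* By commutativity and the hexagon identities, right multiplication by $A$ is left multiplication composed with $\beta_{E,A}$. Likewise, left multiplication by $A'$ is right multiplication composed with $\beta_{A',E}$. The braiding is invertible, respects subobjects, and is the flip when one argument is invariant. ∎

### 2.3 Products on invariants

Let $E_1\in\mathcal C(\mathfrak e_1\oplus\mathfrak d)$ and $E_2\in\mathcal C(\mathfrak d\oplus\mathfrak e_2)$ be algebras, and form $E_1\otimes E_2$ in $\mathcal C(\mathfrak e_1\oplus\mathfrak d\oplus\mathfrak e_2)$. The space $(E_1\otimes E_2)^{\mathfrak d}$ has the braided product. It also has the *naive* product, defined with the ordinary flip and no associators. The next lemma is an algebraic relative of the cabling property of even associators [LM].

**Lemma 2.2.** *There is a central element $\nu\in1+\hbar U(\mathfrak d)[[\hbar]]$ such that $\nu\otimes1$ carries the naive product on $(E_1\otimes E_2)^{\mathfrak d}$ to the braided product, for all $E_1,E_2$. It is fixed by all isometric automorphisms of $\mathfrak d$.*

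*Proof.* The algebras $\mathfrak e_i$ contribute nothing to $1\otimes\beta\otimes1$, so we may ignore them.

For $x\in(X_1\otimes Y_1)^{\mathfrak d}$ and $y\in(X_2\otimes Y_2)^{\mathfrak d}$, let $x\circ y$ and $x\cdot y$ be the images of $x\otimes y$ in $(X_1\otimes X_2)\otimes(Y_1\otimes Y_2)$ under the braided and ordinary interchange maps. On invariants, $u\otimes v$ acts as $uS(v)\otimes1$. Therefore
$$x\circ y=\tau\,(x\cdot y)$$
for an element $\tau\in1+\hbar U(\mathfrak d)^{\otimes2}[[\hbar]]$ acting on $X_1\otimes X_2$. This element is independent of the modules and is fixed by all isometric automorphisms.

The braided interchange is associative up to the associators on the $X$'s and on the $Y$'s. Move the latter to the $X$'s using (1). This gives
$$\Phi\,(\Delta\otimes1)(\tau)\,\tau_{12}\,\Phi^{-1}=(1\otimes\Delta)(\tau)\,\tau_{23}.\tag{2}$$
Taking all the modules to be $U(\mathfrak d)^*[[\hbar]]$ shows that (2) holds in $U(\mathfrak d)^{\otimes3}[[\hbar]]$.

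We also have
$$(\beta_{X_1,X_2}\otimes1)(x\circ y)=(1\otimes\beta_{Y_2,Y_1})(y\circ x).$$
Indeed, by naturality of the braiding, both sides are obtained by inserting $x$ between the two factors of $y$. Hence $e^{\hbar t/2}\tau=\tau_{21}e^{\hbar t/2}$. The element $t$ commutes with invariant elements of $U(\mathfrak d)^{\otimes2}$, so $\tau=\tau_{21}$.

For central $\nu$, replacing $\tau$ by $\Delta(\nu)^{-1}\tau(\nu\otimes\nu)$ preserves (2) and symmetry. If $\tau=1+\hbar^n\tau_n+\cdots$, then $\tau_n$ is a symmetric 2-cocycle in the cobar complex of $U(\mathfrak d)$. Antisymmetrization identifies the second cohomology of that complex with $\Lambda^2\mathfrak d$. So
$$\tau_n=\Delta u-u\otimes1-1\otimes u$$
for some $u$. Under PBW symmetrization the complex is a graded complex of $GL(\mathfrak d)$-modules, so $u$ can be chosen to depend $GL(\mathfrak d)$-equivariantly on $\tau_n$. Then $u$ is fixed by all isometric automorphisms, and in particular is central.

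Using $1+\hbar^nu$ and iterating, we obtain $\nu$ with $\Delta(\nu)=\tau(\nu\otimes\nu)$. This is the assertion. ∎

## 3. Junctions

Let $\mathfrak g,\mathfrak l\subset\mathfrak d$ be Lagrangian subalgebras, and put $\mathfrak h=\mathfrak g\cap\mathfrak l$. Let $\Gamma$ be any group acting on $\mathfrak d$ by isometric automorphisms which preserve $\mathfrak g$ and $\mathfrak l$. Restriction to the orbit of the origin is a surjection
$$\mathcal O(\mathfrak d/\mathfrak g)\otimes\mathcal O(\mathfrak d/\mathfrak l)\longrightarrow\mathcal O(\mathfrak d/\mathfrak h).\tag{3}$$

**Definition 3.1.** A *junction* for $(\mathfrak g,\mathfrak l)$ is a two-sided ideal $K\subset A_{\mathfrak g}\otimes A_{\mathfrak l}$, stable under $\mathfrak d$ and $\Gamma$, such that the quotient is flat and the quotient map reduces to (3).

**Theorem 3.2.** *Every $(\mathfrak d,\mathfrak g,\mathfrak l,\Gamma)$ has a junction.*

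We will use the following criterion. Suppose that $Q$ is a flat, $\Gamma$-equivariant $(A_{\mathfrak g},A_{\mathfrak l})$-bimodule in $\mathcal C(\mathfrak d)$ with reduction $\mathcal O(\mathfrak d/\mathfrak h)$. Suppose also that $1$ lifts to a vector fixed by $\mathfrak d$ and $\Gamma$. Acting on that vector gives a surjection $A_{\mathfrak g}\otimes A_{\mathfrak l}\to Q$, and its kernel is a junction by Lemma 2.1.

In particular, $(\mathfrak g,\mathfrak g)$ has a junction. Also, existence of a junction is symmetric in $\mathfrak g$ and $\mathfrak l$, since the quotient algebra receives homomorphisms from both $A_{\mathfrak g}$ and $A_{\mathfrak l}$.

In the next three lemmas all subalgebras are $\Gamma$-stable, and all constructions are $\Gamma$-equivariant. If $\mathfrak c$ is a subalgebra with $\mathfrak c^\perp\subset\mathfrak c$, then $\mathfrak c^\perp$ is an ideal of $\mathfrak c$, and $\mathfrak c/\mathfrak c^\perp$ is quadratic. The compatibility of such reductions with Drinfeld categories was used by Li-Bland and Ševera [LS1].

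**Lemma 3.3 (composition).** *Let $\mathfrak m\supset\mathfrak h$ be a Lagrangian subalgebra with $\mathfrak m=(\mathfrak g\cap\mathfrak m)+(\mathfrak m\cap\mathfrak l)$. If $(\mathfrak g,\mathfrak m)$ and $(\mathfrak m,\mathfrak l)$ have junctions, so does $(\mathfrak g,\mathfrak l)$.*

*Proof.* Let $Q_1,Q_2$ be the quotient algebras. Put $Q=Q_1\otimes_{A_{\mathfrak m}}Q_2$, with the invariant vector $1\otimes1$. The reduction of $Q_1$ is topologically free over $\mathcal O(\mathfrak d/\mathfrak m)$, so $Q$ is flat by (F2).

The reduction of $Q$ is the ring of functions on the fibre product of two formal homogeneous spaces. This fibre product is smooth, and the hypothesis on $\mathfrak m$ says that $\mathfrak d$ acts transitively on it. The stabilizer is $\mathfrak g\cap\mathfrak m\cap\mathfrak l=\mathfrak h$. The criterion applies. ∎

**Lemma 3.4 (induction).** *Let a subalgebra $\mathfrak c$ contain the Lagrangian subalgebras $\mathfrak g$ and $\mathfrak m$. If $(\mathfrak g/\mathfrak c^\perp,\mathfrak m/\mathfrak c^\perp)$ has a junction in $\mathfrak d'=\mathfrak c/\mathfrak c^\perp$, then $(\mathfrak g,\mathfrak m)$ has one in $\mathfrak d$.*

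*Proof.* Consider the functor $\mathrm{Coind}_{\mathfrak c}^{\mathfrak d}:\mathcal C(\mathfrak d')\to\mathcal C(\mathfrak d)$. Modulo $\mathfrak c^\perp\otimes\mathfrak d+\mathfrak d\otimes\mathfrak c^\perp$, the tensor $t$ is a lift of the inverse form $t'$ of $\mathfrak d'$. The natural maps
$$\textstyle\bigotimes_i\mathrm{Coind}\,X_i\longrightarrow\mathrm{Coind}\,\bigotimes_iX_i$$
therefore intertwine $t_{ij}$ with $t'_{ij}$: this holds after evaluation at the origin, and both sides are $\mathfrak d$-linear.

So coinduction takes algebras to algebras. It preserves flatness, and takes $\mathcal O(\mathfrak d'/(\mathfrak a/\mathfrak c^\perp))$ to $\mathcal O(\mathfrak d/\mathfrak a)$ whenever $\mathfrak c^\perp\subset\mathfrak a\subset\mathfrak c$. Apply it to the quotient algebra of the given junction, and use the criterion. ∎

**Lemma 3.5 (transversality).** *Let $\mathfrak c$ be a subalgebra with $\mathfrak c^\perp\subset\mathfrak c$ and $\mathfrak c+\mathfrak l=\mathfrak d$. Let $\mathfrak m$ be the Lagrangian subalgebra $(\mathfrak l\cap\mathfrak c)+\mathfrak c^\perp$. Then $(\mathfrak m,\mathfrak l)$ has a junction.*

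*Proof.* Put $\mathfrak d'=\mathfrak c/\mathfrak c^\perp$, $\mathfrak l'=\mathfrak m/\mathfrak c^\perp$ and $\mathfrak e=\mathfrak d\oplus\overline{\mathfrak d'}$. The map $x\mapsto(x,x+\mathfrak c^\perp)$ embeds $\mathfrak c$ as a Lagrangian subalgebra of $\mathfrak e$. Let $P\in\mathcal C(\mathfrak e)$ be the corresponding commutative algebra, and put $W=P\otimes A_{\mathfrak l}$.

Since $\mathfrak c+\mathfrak l=\mathfrak d$, the $\mathfrak e$-module $W$ is $\mathcal O(\mathfrak e/(\mathfrak l\cap\mathfrak c))[[\hbar]]$. Here subalgebras of $\mathfrak c$ are embedded in $\mathfrak e$ as above. Similarly, the $\mathfrak e$-module $P\otimes A_{\mathfrak l'}$ is $\mathcal O(\mathfrak e/\mathfrak m)[[\hbar]]$. Lemma 2.2 thus gives algebra isomorphisms
$$W^{\mathfrak d}\cong A_{\mathfrak l'}\ \text{ in }\mathcal C(\overline{\mathfrak d'}),\qquad (P\otimes A_{\mathfrak l'})^{\mathfrak d'}\cong A_{\mathfrak m}\ \text{ in }\mathcal C(\mathfrak d).$$
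Because $P$ is commutative, its multiplication is an algebra homomorphism. Hence so is the composite
$$P\otimes A_{\mathfrak l'}\longrightarrow P\otimes W\cong(P\otimes P)\otimes A_{\mathfrak l}\longrightarrow W.$$
Taking $\mathfrak d'$-invariants gives a homomorphism $A_{\mathfrak m}\to Q:=W^{\mathfrak d'}$. There is also the homomorphism $A_{\mathfrak l}\to Q$ given by $a\mapsto1\otimes a$.

The algebra $Q$ is flat with reduction $\mathcal O(\mathfrak d/(\mathfrak l\cap\mathfrak c))$, and $\mathfrak l\cap\mathfrak c=\mathfrak l\cap\mathfrak m$. Both homomorphisms reduce to the natural pullbacks, since their reductions are equivariant and preserve evaluation at the origin. The criterion applies. ∎

## 4. Reduction to two cases

**Proposition 4.1.** *Suppose that Theorem 3.2 fails. Choose a counterexample with $\dim\mathfrak d$ minimal and, subject to this, $\dim\mathfrak h$ maximal. Then there is a semisimple Lie algebra $\mathfrak s$ such that one of the following holds.*

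- **(I)** $\mathfrak d=\mathfrak s\ltimes\mathfrak s^*$, $\mathfrak g=\mathfrak s$, *and* $\mathfrak l=e^{\mathrm{ad}\chi}\mathfrak s$ *for some* $\chi\in\mathfrak s^*$.
- **(II)** $\mathfrak d=\mathfrak s\oplus\bar{\mathfrak s}$, $\mathfrak g$ *is the diagonal, and $\mathfrak l$ is the graph of an isometric automorphism $\theta$.*

*In both cases $\Gamma$ acts through automorphisms of $\mathfrak s$, which fix $\chi$ or commute with $\theta$.*

*Proof.* We have $\mathfrak g\ne\mathfrak l$. In this proof, *stable* means $\Gamma$-stable.

**Step 1.** *Every proper stable subalgebra $\mathfrak c\supset\mathfrak g$ satisfies*
$$\mathfrak c\cap\mathfrak l=\mathfrak h,\qquad\mathfrak c+\mathfrak l\ne\mathfrak d.\tag{4}$$

Indeed, $0\neq\mathfrak c^\perp\subset\mathfrak g$. Put $\mathfrak m=(\mathfrak l\cap\mathfrak c)+\mathfrak c^\perp$. By minimality of $\dim\mathfrak d$ and Lemma 3.4, $(\mathfrak g,\mathfrak m)$ has a junction. By Lemma 3.3, $(\mathfrak m,\mathfrak l)$ has none. Since $\mathfrak m\cap\mathfrak l=\mathfrak c\cap\mathfrak l\supset\mathfrak h$, maximality of $\dim\mathfrak h$ gives the first assertion. Lemma 3.5 gives the second.

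The same holds with $\mathfrak g$ and $\mathfrak l$ interchanged. In particular, $\mathfrak g$ and $\mathfrak l$ generate $\mathfrak d$.

**Step 2.** *For a stable ideal $\mathfrak j$, either $\mathfrak g+\mathfrak j=\mathfrak l+\mathfrak j=\mathfrak d$, or $\mathfrak j\cap(\mathfrak g+\mathfrak l)=0$.*

By the second part of (4), if one of $\mathfrak g+\mathfrak j$ and $\mathfrak l+\mathfrak j$ equals $\mathfrak d$, so does the other. Suppose both are proper. If $a+b\in\mathfrak j$ with $a\in\mathfrak g$ and $b\in\mathfrak l$, the first part of (4) gives $a,b\in\mathfrak h$. Hence
$$\mathfrak j_0:=\mathfrak j\cap(\mathfrak g+\mathfrak l)=\mathfrak j\cap\mathfrak g=\mathfrak j\cap\mathfrak l.$$
This space is normalized by $\mathfrak g$ and $\mathfrak l$, so it is an ideal. The ideal $\mathfrak j_0^\perp$ contains $\mathfrak g$ and $\mathfrak l$, so $\mathfrak j_0=0$.

**Step 3.** Choose a stable ideal $\mathfrak j$ maximal subject to $\mathfrak j\cap(\mathfrak g+\mathfrak l)=0$. Then $\mathfrak g$ and $\mathfrak l$ embed as proper subalgebras of $\mathfrak d/\mathfrak j$. By Step 2, every nonzero stable ideal of $\mathfrak d/\mathfrak j$ spans it together with $\mathfrak g$, and also together with $\mathfrak l$. So neither $\mathfrak g$ nor $\mathfrak l$ contains such an ideal.

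Let $V=\mathfrak j'/\mathfrak j$ be a minimal nonzero stable ideal of $\mathfrak d/\mathfrak j$. It is abelian or semisimple.

*Case (a): $V$ is abelian.* The centralizer of $V$ in $\mathfrak g$ is a stable ideal of $\mathfrak d/\mathfrak j$, so it is zero. In particular $\mathfrak d=\mathfrak g\oplus\mathfrak j'$. The socle of the $\mathfrak g$-module $V$ is a stable ideal, so $V$ is a faithful semisimple $\mathfrak g$-module. Thus $\mathfrak g$ is reductive.

Taking orthogonals gives $\mathfrak d/\mathfrak j'^\perp\cong\mathfrak g$. Its ideal $\mathfrak j^\perp/\mathfrak j'^\perp\cong V^*$ is a faithful $\mathfrak g$-module. A reductive Lie algebra acts faithfully on one of its ideals only if it is semisimple and the ideal is the whole algebra. So $\mathfrak g$ is semisimple and $\mathfrak j=0$.

Now $V=[\mathfrak g,V]$ is abelian, hence isotropic, and $\mathfrak d=\mathfrak g\ltimes\mathfrak g^*$. The subalgebra $\mathfrak l$ is another complement to $V$. By Whitehead's lemma it equals $e^{\mathrm{ad}\chi}\mathfrak g$ for a unique $\chi\in V$. This is (I).

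*Case (b): $V$ is semisimple and $V\ne\mathfrak d/\mathfrak j$.* Then $\mathfrak d/\mathfrak j=V\oplus V'$, where $V'\neq0$ is the centralizer of $V$. The space $\mathfrak g\cap V$ is normalized by $\mathfrak g+V'=\mathfrak d/\mathfrak j$, so it is zero. Likewise $\mathfrak g\cap V'=0$. Thus $\mathfrak g$ is the graph of an isomorphism $V\cong V'$, and so is $\mathfrak l$. Counting dimensions gives $\mathfrak j=0$. This is (II).

*Case (c): $V=\mathfrak d/\mathfrak j$ is semisimple.* We derive a contradiction. The stable ideal $\mathfrak s=\mathfrak j^\perp\cong V^*$ is minimal. By (4), $\mathfrak g+\mathfrak j+\mathfrak l\neq\mathfrak d$, which means $\mathfrak h\cap\mathfrak s\ne0$. So $\mathfrak s\not\subset\mathfrak j$, and $\mathfrak d=\mathfrak s\oplus\mathfrak j$. Since $\Gamma$ permutes the simple factors of $\mathfrak s$ transitively, the form on $\mathfrak s$ is a multiple of the Killing form. From now on, orthogonals are taken in $\mathfrak s$.

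The projection $\mathfrak c_1$ of $\mathfrak g$ to $\mathfrak s$ is proper, and $\mathfrak c_1^\perp=\mathfrak g\cap\mathfrak s\subset\mathfrak c_1$. A maximal subalgebra $\mathfrak q\supset\mathfrak c_1$ has the nonzero isotropic ideal $\mathfrak q^\perp$, which is solvable by Cartan's criterion. By Morozov's theorem, a maximal subalgebra that is not semisimple is parabolic. So $\mathfrak c_1$ lies in a proper parabolic subalgebra.

Recall that if $\mathfrak p,\mathfrak p'$ are parabolic with nilradicals $\mathfrak n=\mathfrak p^\perp$ and $\mathfrak n'=\mathfrak p'^\perp$, then $(\mathfrak p\cap\mathfrak p')+\mathfrak n$ is parabolic with nilradical $\mathfrak n+(\mathfrak p\cap\mathfrak n')$. If both contain $\mathfrak c_1$, then $\mathfrak n\subset\mathfrak c_1\subset\mathfrak p'$, so $\mathfrak p\cap\mathfrak p'$ is parabolic. Thus there is a smallest parabolic $\mathfrak p_1\supset\mathfrak c_1$. It is proper and stable, and its nilradical $\mathfrak n_1$ lies in $\mathfrak g$. Define $\mathfrak p_2$ and $\mathfrak n_2\subset\mathfrak l$ from $\mathfrak l$ in the same way.

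For every proper stable parabolic $\mathfrak q\supset\mathfrak p_1$, applying (4) to $\mathfrak q\oplus\mathfrak j$ gives
$$\mathfrak q\cap\mathfrak n_2\subset\mathfrak g\cap\mathfrak s\subset\mathfrak p_1.\tag{5}$$
Taking $\mathfrak q=\mathfrak p_1$ shows that $\mathfrak c_1$ is orthogonal to $\mathfrak n_1+(\mathfrak p_1\cap\mathfrak n_2)$. By minimality of $\mathfrak p_1$, we get $\mathfrak p_1\cap\mathfrak n_2\subset\mathfrak n_1$. Symmetrically, $\mathfrak p_2\cap\mathfrak n_1\subset\mathfrak n_2$. So $\mathfrak p_1$ and $\mathfrak p_2$ have the same Levi factor with respect to a common Cartan subalgebra.

Let $\xi$ be a real coweight defining $\mathfrak p_2$. It vanishes exactly on the roots of this Levi factor. Choose a positive system inside $\mathfrak p_1$, and let $\Pi$ be the set of simple roots in $\mathfrak n_1$. It indexes the minimal parabolics $\mathfrak q_\alpha\supsetneq\mathfrak p_1$, which $\Gamma$ permutes. The subset
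$$\Pi_-=\{\alpha\in\Pi:\alpha(\xi)<0\}=\{\alpha\in\Pi:\mathfrak q_\alpha\cap\mathfrak n_2\not\subset\mathfrak p_1\}$$
is stable. There are three possibilities.

- If $\Pi_-=\emptyset$, then $\mathfrak p_1=\mathfrak p_2$, so $\mathfrak g$ and $\mathfrak l$ do not generate $\mathfrak d$.
- If $\Pi_-=\Pi$, the two parabolics are opposite. Then $(\mathfrak p_1\oplus\mathfrak j)+\mathfrak l=\mathfrak d$, contrary to (4).
- Otherwise, the $\mathfrak q_\alpha$ with $\alpha\in\Pi_-$ generate a proper stable parabolic which violates (5).

So case (c) does not occur. ∎

## 5. The two remaining cases

We construct junctions in cases (I) and (II). This completes the proof of Theorem 3.2. The ideal is first constructed at the semisimple part of $\chi$ or $\theta$, and then transported to the point we need.

### 5.1 Geometry

Let $\mathbf S$ be the simply connected group with Lie algebra $\mathfrak s$. We define an algebraic group $D\supset\mathbf S$ with Lie algebra $\mathfrak d$, an affine homogeneous $D$-space $Z$, points $z,z_0\in Z$, and a reductive group $\Gamma_0$.

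- In case (I), take $D=\mathbf S\ltimes\mathfrak s^*$ and $Z=\mathfrak s^*$. Put $z=\chi$, and let $z_0$ be its semisimple part. Let $\Gamma_0$ be the stabilizer of $z_0$ in $\mathrm{Aut}(\mathfrak s)$.
- In case (II), take $D=\mathbf S\times\mathbf S$ with $\mathbf S$ diagonal. Write the Jordan decomposition as $\theta=\theta_s\,\mathrm{Ad}(u)$, with $u\in\mathbf S$ unipotent. Take $Z=\mathbf S$ with action $(a,b)x=ax\,\theta_s^{-1}(b)^{-1}$, and put $z=u^{-1}$, $z_0=1$. Let $\Gamma_0$ be the group of isometric automorphisms of $\mathfrak s$ that commute with $\theta_s$.

The isotropy algebra of $z$ is $\mathfrak l$. That of $z_0$ is a Lagrangian subalgebra $\mathfrak l_0$. The orbit $\mathbf Sz_0$ is closed and lies in the closure of $\mathbf Sz$. The stabilizer $H_0\subset\mathbf S$ of $z_0$ is connected and reductive; for these standard facts see [Bo, §9] and [St]. Its Lie algebra is $\mathfrak h_0=\mathfrak g\cap\mathfrak l_0$. The group $\Gamma_0$ acts on $(D,\mathbf S,Z,z_0)$ and contains the images of $H_0$ and $\Gamma$. The group $\Gamma$ also fixes $z$.

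Put $Y=D/\mathbf S\times Z=D\times_{\mathbf S}Z$, with points $y=(e\mathbf S,z)$ and $y_0=(e\mathbf S,z_0)$. The normal space to $Dy_0$ at $y_0$ is
$$N=\mathfrak d/(\mathfrak g+\mathfrak l_0)=\mathfrak h_0^*.$$
Fix a Luna slice [Lu] for the action of $\mathbf S$ on $Z$ at $z_0$. It gives an identification
$$\hat{\mathcal O}_{Y,y_0}=\mathrm{Coind}_{\mathfrak h_0}^{\mathfrak d}\hat{\mathcal O}_{N,0}.\tag{6}$$
It also gives a closed embedding $D\times_{H_0}C\subset Y$ for each $H_0$-stable closed subscheme $C\subset N$ supported on the nilpotent cone. The closure of $Dy$ is $D\times_{H_0}\overline{\mathbb O}$ for a nilpotent orbit $\mathbb O\subset\mathfrak h_0^*$. This orbit is $\Gamma$-stable, because $\overline{\mathbb O}$ is the normal cone of $\overline{Dy}$ along $Dy_0$ at $y_0$.

### 5.2 The input from nilpotent orbits

We use the following theorem of Losev [Lo], in the form given in [LMM]. For a nilpotent orbit $\mathbb O$ of a semisimple Lie algebra $\mathfrak a$, the graded Poisson algebra $\mathbb C[\mathbb O]$ has a canonical filtered quantization $\mathcal A$. It has a unique quantum comoment map $U(\mathfrak a)\to\mathcal A$, whose kernel is called the unipotent ideal of $\mathbb O$.

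**Lemma 5.1.** *There is a $\Gamma$-stable two-sided ideal $\mathcal J\subset U(\mathfrak h_0)$ such that $\mathrm{gr}\,\mathcal J$ defines a generically reduced subscheme of $\mathfrak h_0^*$ with support $\overline{\mathbb O}$.*

*Proof.* Take the ideal generated by the centre of $\mathfrak h_0$ and the unipotent ideal of $\mathbb O$ for $[\mathfrak h_0,\mathfrak h_0]$. Being canonical, it is preserved by the automorphisms which preserve $\mathbb O$.

The ring $\mathbb C[\mathbb O]$ is the normalization of $\mathbb C[\overline{\mathbb O}]$. So $\mathcal A$ induces a good filtration on $U(\mathfrak h_0)/\mathcal J$, whose associated graded module is a nonzero submodule of $\mathbb C[\mathbb O]$. This module has support $\overline{\mathbb O}$ and multiplicity one. Support and multiplicity do not depend on the good filtration. ∎

For trivial $\Gamma$, the existence of such an ideal is an earlier theorem of Premet [P].

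### 5.3 A splitting lemma

The next lemma is a standard quantum form of Weinstein's splitting and formal linearization theorems [W].

Let $\Lambda$ be a flat associative $R$-algebra whose reduction is a power series ring in finitely many commuting variables. Write $\{\,,\}=\hbar^{-1}[\,,\,]$. Let $T^*$ be the cotangent space of $\Lambda/\hbar$ at the origin, and let $\omega$ be the Poisson form on it. The kernel $\mathfrak k$ of $\omega$ is a Lie algebra under the linearized bracket. Let a reductive group $\Gamma_0$ act on $\Lambda$, rationally modulo each power of the maximal ideal.

**Lemma 5.2.** *Suppose that $\mathfrak k$ is reductive, and let $\mathfrak a\subset\mathfrak k$ be a $\Gamma_0$-stable semisimple ideal. There is an equivariant lift $\iota$ of $\mathfrak a$ to the maximal ideal of $\Lambda$ with $\{\iota x,\iota x'\}=\iota[x,x']$. Moreover, $\Lambda$ is topologically generated by $\iota(\mathfrak a)$ and its centralizer.*

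*Proof.* Give lifts of the coordinates degree 1, and give $\hbar$ degree 2. This defines a decreasing filtration with $\{F^i,F^j\}\subset F^{i+j-2}$. Choose an invariant decomposition $T^*=V\oplus\mathfrak k$. Under Weyl symmetrization, $\mathrm{gr}\,\Lambda=S(T^*)[\hbar]$, and the operators $\{v,\cdot\}$ for $v\in V$ are the partial derivatives in the variables from $V$.

Choose an equivariant lift $i:V\to F^1$. Suppose that the errors $\{iv,iw\}-\omega(v,w)$ lie in $F^n$, with $n\ge1$. By the Jacobi identity their symbols form a closed 2-form. The polynomial Poincaré lemma gives an equivariant correction of $i$ in $F^{n+1}$ which moves the errors into $F^{n+1}$. In the limit, $\{iv,iw\}=\omega(v,w)$.

The same argument with 1-forms lifts $\mathfrak k$ to the centralizer $\Lambda'$ of $i(V)$. Hence $\mathrm{gr}\,\Lambda'=S(\mathfrak k)[\hbar]$. The Lie algebra $\Lambda'\cap F^1$ is an extension of $\mathfrak k$ by the pronilpotent ideal $\Lambda'\cap F^2$.

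Now lift $[\mathfrak k,\mathfrak k]$ homomorphically, one degree at a time. At each step the lifts form a nonempty affine space by Whitehead's lemma, and $\Gamma_0$ has a fixed point in it. By complete reducibility, the centre of $\mathfrak k$ lifts to elements of $\Lambda'$ commuting with the lift of $[\mathfrak k,\mathfrak k]$. These lifts and $i(V)$ generate $\Lambda$. ∎

### 5.4 An ideal at $y_0$

Let $E=A_{\mathfrak g}\otimes A_{\mathfrak l_0}=\hat{\mathcal O}_{Y,y_0}[[\hbar]]$, and denote its product by $*$. It is associative only in $\mathcal C(\mathfrak d)$. We pass to an ordinary associative algebra as follows.

For a Lie algebra $\mathfrak a$, let $\hat U(\mathfrak a)$ be the Rees algebra of $U(\mathfrak a)$, generated by $\hbar$ and the elements $\hat x=\hbar x$, and completed at the ideal they generate. We have
$$\Delta(\hat x)=x\otimes\hbar+1\otimes\hat x,\qquad\hbar t_{23}=\sum1\otimes e_a\otimes\hat e^a.$$
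So the last tensor factors of $\Delta(u)=\sum u_{(1)}\otimes u_{(2)}$, for $u\in\hat U(\mathfrak d)$, and of $\Phi^{-1}=\sum\phi^1\otimes\phi^2\otimes\phi^3$ can be taken in $\hat U(\mathfrak d)$. The sums are finite modulo each power of its maximal ideal. The quasi-Hopf smash product [BPV]
$$(f\otimes u)(f'\otimes v)=\sum(\phi^1f)*(\phi^2u_{(1)}f')\otimes\phi^3u_{(2)}v$$
therefore makes $\Lambda=E\otimes\hat U(\mathfrak d)$ an associative algebra. It acts on $E$ by $(f\otimes u)f'=f*(uf')$.

Every nonconstant word in $\Phi^{-1}$ contains both $\hbar t_{12}$ and $\hbar t_{23}$. It follows that $\Lambda/\hbar$ is the commutative power series ring of $Y\times\mathfrak d^*$ at $(y_0,0)$.

**Lemma 5.3.** *For this algebra $\Lambda$, we have $\mathfrak k\cong\mathfrak h_0\oplus\mathfrak h_0$. The conormal space $N^*$ is an ideal of $\mathfrak k$, isomorphic to $\mathfrak h_0$.*

*Proof.* For $x,x'\in\mathfrak d$ and a function $f$ on $Y$, we have $\{\hat x,\hat x'\}=\widehat{[x,x']}$ and $\{\hat x,f\}=xf$.

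Denote the actions of $\mathfrak d$ on the two factors of $Y$ by superscripts $(1)$ and $(2)$. Then
$$f*f'=ff'+\tfrac\hbar2\sum(e_a^{(2)}f)(e^{a(1)}f')+O(\hbar^2).$$
Since $\mu\circ t=0$ on each factor, modulo $\hbar$ we obtain
$$\{f,f'\}=\tfrac12\sum\big((e_a^{(2)}-e_a^{(1)})f\big)\,(e^af')+\text{terms }(uf)(u'f')\,w.\tag{7}$$
The last terms come from $\Phi$. In them $u,u'\in U(\mathfrak d)$ act diagonally, and $w$ is a function on $\mathfrak d^*$ vanishing at $0$.

Let $\mathcal P$ be the ideal of the orbit $Dy_0$. It is $\mathfrak d$-stable. The formulas show that $N^*\oplus\mathfrak h_0$ lies in the kernel of $\omega$. On the quotient $(\mathfrak d/\mathfrak h_0)^*\oplus\mathfrak d/\mathfrak h_0$, the second summand is isotropic and pairs perfectly with the first. So $\mathfrak k=N^*\oplus\mathfrak h_0$ as a vector space.

For $f\in\mathcal P$ put $b(f)=\sum(e_a^{(2)}f)(y_0)\,e^a$. This gives the equivariant identification $N^*=\mathfrak h_0$. For $f,f'\in\mathcal P$, formula (7) shows that $\{f,f'\}$ has the same linear part as the derivative of $f'$ along $b(f)$. Its class in $N^*$ is therefore $[b(f),b(f')]$. Hence $\mathfrak k$ is the semidirect product of $\mathfrak h_0$ with itself under the adjoint action, which is isomorphic to $\mathfrak h_0\oplus\mathfrak h_0$. ∎

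Apply Lemma 5.2 to $\mathfrak a=[N^*,N^*]$. By (6), the centre of $N^*=\mathfrak h_0$ lifts to $\mathfrak d$-invariant functions in $\mathcal P$, and we choose this lift $\Gamma_0$-equivariantly. These functions are central in $E$ by Lemma 2.1, and hence central in $\Lambda$. We obtain a $\Gamma_0$-equivariant homomorphism
$$\iota:\hat U(\mathfrak h_0)\to\Lambda$$
whose image and centralizer together generate $\Lambda$.

The functions $\iota(\hat x)1\bmod\hbar$ define an equivariant formal map $\psi:(Y,y_0)\to(\mathfrak h_0^*,0)$. Its differential is the projection to $N$. Complete its components to a coordinate system by adding functions $w_1,\dots,w_n$. The action map
$$\hat U(\mathfrak h_0)\otimes R[[w_1,\dots,w_n]]\longrightarrow E\tag{8}$$
is an isomorphism modulo $\hbar$, and hence an isomorphism.

Let $\mathcal J_\hbar\subset\hat U(\mathfrak h_0)$ be the completed Rees ideal of $\mathcal J$. Let $K_0$ be the closed span of $\iota(\mathcal J_\hbar)E$. By (8), $E/K_0$ is flat with reduction $\hat{\mathcal O}_{Y,y_0}/I$, where $I$ is generated by $\psi^*(\mathrm{gr}\,\mathcal J)$.

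The subspace $K_0$ is stable under $\Gamma$, under the image of $\iota$, and under the centralizer of that image. It is therefore a $\Lambda$-submodule. So $K_0$ is a left ideal of $E$, stable under $\hbar\mathfrak d$. Since $E/K_0$ is flat, it is stable under $\mathfrak d$.

### 5.5 From $y_0$ to $y$

**The classical ideal is algebraic.** The ideal $I$ is $\mathfrak d$-stable, so under (6) it is coinduced from an ideal $I_N\subset\hat{\mathcal O}_{N,0}$. This ideal is the pullback of $\mathrm{gr}\,\mathcal J$ by $\psi|_N$, an $H_0$-equivariant formal automorphism tangent to the identity.

The ring $\mathbb C[N]/\mathrm{gr}\,\mathcal J$ has finite $H_0$-multiplicities, because it is supported on the nilpotent cone. Being graded, it is the $H_0$-finite part of its completion. So the $H_0$-finite part of $\hat{\mathcal O}_{N,0}/I_N$ is isomorphic to it. The image of $\mathbb C[N]$ is dense and the multiplicities are finite, so $\mathbb C[N]$ maps onto this finite part.

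It follows that $I_N$ is the completed ideal of a closed subscheme $C\subset N$ which is equivariantly isomorphic to $\mathrm{Spec}(\mathbb C[N]/\mathrm{gr}\,\mathcal J)$. In particular, $C$ is generically reduced and its support is the closure of a nilpotent orbit. The support is a cone with tangent cone $\overline{\mathbb O}$, so it equals $\overline{\mathbb O}$.

Let $I_{\rm alg}\subset\mathbb C[Y]$ be the ideal of $D\times_{H_0}C$. Near $y$ it is the reduced ideal of the orbit $Dy$. Since $H_0$ is connected, every finite-dimensional rational $D$-module $V$ satisfies
$$\mathrm{Hom}_{\mathfrak d}(V,\hat{\mathcal O}_{Y,y_0}/I)=\mathrm{Hom}_{H_0}(V,\mathbb C[C])=\mathrm{Hom}_D(V,\mathbb C[Y]/I_{\rm alg}).\tag{9}$$
In particular, $I\cap\mathbb C[Y]=I_{\rm alg}$. Moreover, $\mathrm{Hom}_D(V,\mathbb C[Y])=\mathrm{Hom}_{\mathbf S}(V,\mathbb C[Z])$ maps onto the space (9), because $\mathbf S$ is reductive.

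**The quantum ideal is algebraic.** The coefficients of $*$ are algebraic bidifferential operators on $Y$. So $*$ is defined on $\mathbb C[Y][[\hbar]]$, and completion at $y$ gives $A_{\mathfrak g}\otimes A_{\mathfrak l}$. Put
$$K_{\rm alg}=K_0\cap\mathbb C[Y][[\hbar]].$$
This is a left ideal, stable under $\mathfrak d$ and $\Gamma$, with torsion-free quotient.

We claim that its reduction is all of $I_{\rm alg}$. Let $\varphi_0:V\hookrightarrow I_{\rm alg}$ be a finite-dimensional $D$-submodule. The composite $V\to E/K_0$ is divisible by $\hbar$. By the surjectivity just noted, there is an equivariant map $\varphi_1:V\to\mathbb C[Y]$ such that $\varphi_0+\hbar\varphi_1$ becomes divisible by $\hbar^2$ in $E/K_0$. Continuing gives a map $\sum\hbar^n\varphi_n:V\to K_{\rm alg}$. This proves the claim.

**Completion at $y$.** Let $K$ be the closure of $K_{\rm alg}$ in $A_{\mathfrak g}\otimes A_{\mathfrak l}$. It is a left ideal stable under $\mathfrak d$ and $\Gamma$, so it is two-sided by Lemma 2.1. Its image modulo $\hbar$ is the completion of $I_{\rm alg}$ at $y$, which is the kernel of (3).

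It remains to check that the quotient is flat. Choose generators $f_i$ of $I_{\rm alg}$ and lifts $\tilde f_i\in K_{\rm alg}$. Let $k\in K$ be divisible by $\hbar$, and write $k=\lim k_n$ with $k_n\in K_{\rm alg}$. The reductions of the $k_n$ tend to zero in the adic topology at $y$. By the Artin–Rees lemma, they can be written as $\sum_ia_{n,i}f_i$ with $a_{n,i}\in\mathbb C[Y]$ tending to zero. Then
$$k_n-\sum_ia_{n,i}*\tilde f_i\ \in\ \hbar K_{\rm alg},$$
and these elements still converge to $k$. Hence $k\in\hbar K$.

So $K$ is a junction. Together with Proposition 4.1, this proves Theorem 3.2. ∎

## 6. Proofs of the main theorems

### 6.1 The formal case

Let $\mathfrak g$ be a finite-dimensional complex Lie bialgebra. Let $\mathfrak d=\mathfrak g\oplus\mathfrak g^*$ be its double, with canonical element $r=\sum x_i\otimes x^i$. We recall the construction of [EK1, §§2–4].

Put $M_+=\mathrm{Ind}_{\mathfrak g}^{\mathfrak d}\mathbb C$ and $M_-=\mathrm{Ind}_{\mathfrak g^*}^{\mathfrak d}\mathbb C$, and identify $M_+\otimes M_-$ with $U(\mathfrak d)$. The coproduct of this braided tensor product coalgebra sends $1$ to a twist $J=1+\frac\hbar2r+\cdots$. Then $U(\mathfrak d)[[\hbar]]$ is a Hopf algebra with coproduct $J^{-1}\Delta(\cdot)J$. Its Hopf subalgebra $U_\hbar(\mathfrak g)$ corresponds, through right multiplication, to the endomorphisms of $M_+\otimes M_-$ of the form
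$$(1\otimes\varphi)\,\Phi\,(\Delta_{M_+}\otimes1),\qquad\varphi\in\mathrm{Hom}_{\mathfrak d}(M_+\otimes M_-,M_-)[[\hbar]].$$

By (1), transposition turns this coalgebra into the algebra $\mathcal D=A_{\mathfrak g}\otimes A_{\mathfrak g^*}$. We have $(V\otimes\mathcal D)^{\mathfrak d}=V$ naturally in $V$. Under this identification:

- if $V$ is an algebra, the naive product is $\mu\circ J$;
- $U_\hbar(\mathfrak g)$ acts through endomorphisms of $\mathcal D$ as a left $A_{\mathfrak g}$-module.

For a Lagrangian subalgebra $\mathfrak l$, let $A_{\mathfrak l}^J$ be $A_{\mathfrak l}$ with the product $\mu\circ J$. It is an associative $U_\hbar(\mathfrak g)$-module algebra. Its classical Poisson bracket is
$$\{f,f'\}=\sum(x_if)(x^if').\tag{10}$$

**Proposition 6.1.** *A junction $K$ for $(\mathfrak l,\mathfrak g)$ determines a $U_\hbar(\mathfrak g)$-stable two-sided ideal $\mathcal I\subset A_{\mathfrak l}^J$ with flat quotient. The quotient map reduces to the restriction $\mathcal O(\mathfrak d/\mathfrak l)\to\mathcal O(\mathfrak g/(\mathfrak g\cap\mathfrak l))$.*

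*Proof.* Put $Q=(A_{\mathfrak l}\otimes A_{\mathfrak g})/K$. By Lemma 2.2 there is an algebra homomorphism
$$A_{\mathfrak l}^J\cong(A_{\mathfrak l}\otimes\mathcal D)^{\mathfrak d}\cong\big((A_{\mathfrak l}\otimes A_{\mathfrak g})\otimes A_{\mathfrak g^*}\big)^{\mathfrak d}\longrightarrow(Q\otimes A_{\mathfrak g^*})^{\mathfrak d}.\tag{11}$$
Let $\mathcal I$ be its kernel. Since $K$ is a right $A_{\mathfrak g}$-submodule, $K\otimes A_{\mathfrak g^*}$ is preserved by the left $A_{\mathfrak g}$-module endomorphisms of $\mathcal D$. Since $\nu$ is central, it follows that $\mathcal I$ is $U_\hbar(\mathfrak g)$-stable.

Put $\mathfrak h=\mathfrak g\cap\mathfrak l$. The reduction of $Q\otimes A_{\mathfrak g^*}$ is the ring of functions on a formal disc with free $\mathfrak d$-action, because $\mathfrak h\cap\mathfrak g^*=0$. By (F1), the target of (11) is flat with reduction $\mathcal O(\mathfrak d/\mathfrak h)^{\mathfrak g^*}=\mathcal O(\mathfrak g/\mathfrak h)$. The reduction of (11) is the restriction map, so (11) is surjective. ∎

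This quantizes all formal Poisson homogeneous spaces. To globalize, we need a description of $\mathcal I$. Let
$$\Theta:V\to V\otimes A_{\mathfrak g}$$
be the composite of the two isomorphisms in (11), with $V$ in place of $A_{\mathfrak l}$, and evaluation of $A_{\mathfrak g^*}$ at the origin. Each coefficient of $\Theta$, in $\hbar$ and in the variables of $A_{\mathfrak g}$, is the action of an element of $U(\mathfrak d)$ that does not depend on $V$. Evaluation is injective on $(Q\otimes A_{\mathfrak g^*})^{\mathfrak d}$, so
$$\mathcal I=\Theta^{-1}(K).\tag{12}$$

### 6.2 Proof of Theorem A

The group $G$ acts on the double $\mathfrak d$ by isometric automorphisms preserving $\mathfrak g$. For $x\in X$, regard $T_x^*X$ as a subspace of $\mathfrak g^*$. By Drinfeld's theorem [D2],
$$\mathfrak l_x=\{a+\alpha:\ a\in\mathfrak g,\ \alpha\in T^*_xX,\ a|_x+\pi_x(\alpha,\cdot)=0\}$$
is a Lagrangian subalgebra. Its intersection with $\mathfrak g$ is the isotropy algebra of $x$, and $\mathfrak l_{\gamma x}=\gamma\mathfrak l_x$ for $\gamma\in G$.

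Let $Z_x$ be the germ of a transitive $\mathfrak d$-manifold with isotropy algebra $\mathfrak l_x$. It contains the germ of $X$ as a $\mathfrak g$-orbit. At nearby points $x'\in X$ it is uniquely equivariantly isomorphic to $Z_{x'}$. So the germs of smooth, or holomorphic, functions on the $Z_x$ form a sheaf $\mathcal F$ on $X$. It has a $\mathfrak d$-action and a restriction map to the sheaf $\mathcal O_X$ of functions on $X$. In the real case we now complexify all functions and Lie algebras.

The sheaf $\mathcal F[[\hbar]]$, with product $\mu\circ J$, is a sheaf of $U_\hbar(\mathfrak g)$-module algebras. Its bracket (10) restricts to $\pi$. Indeed, $\alpha=\sum(x_if)(x)\,x^i$ is the differential of $f|_X$ at $x$, and $(\alpha f')(x)=\pi_x(\alpha,df')$ by the definition of $\mathfrak l_x$.

Fix $o\in X$. Apply Theorem 3.2 to $(\mathfrak l_o,\mathfrak g)$, with $\Gamma$ the full stabilizer of $o$, to obtain a junction $K$. For $x=\gamma o$, the junction $\gamma K$ for $(\mathfrak l_x,\mathfrak g)$ depends only on $x$. Let $\mathcal I_x\subset A^J_{\mathfrak l_x}$ be the corresponding ideal. Writing $\hat f_x$ for the Taylor series of $f$ at $x$, define a subsheaf
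$$\mathscr I=\{f\in\mathcal F[[\hbar]]:\hat f_x\in\mathcal I_x\text{ for all }x\}.$$
It is a sheaf of $U_\hbar(\mathfrak g)$-stable two-sided ideals. We must identify the quotient.

For a continuous functional $\eta:A_{\mathfrak l_o}\otimes A_{\mathfrak g}\to R$ vanishing on $K$, put
$$(T_\eta f)(\gamma)=\eta\big(\gamma^{-1}\Theta\hat f_{\gamma o}\big),\qquad\gamma\in G.$$
Each coefficient in $\hbar$ depends on a finite jet of $f$. By (12), this expression vanishes if $\hat f_{\gamma o}\in\mathcal I_{\gamma o}$. Its derivative along the left-invariant vector field $a\in\mathfrak g$ is $-T_{\eta\circ a}f$, and $\eta\circ a$ again vanishes on $K$. So all its derivatives at $\gamma$ vanish under the same hypothesis.

Since the quotient by $K$ is flat, we can choose $\eta$ reducing to evaluation at the origin. Pull $T_\eta$ back along a local section of $G\to X$. This gives a locally defined series of differential operators
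$$T:\mathcal F[[\hbar]]\to\mathcal O_X[[\hbar]],\qquad Tf\equiv f|_X\pmod\hbar.$$
By the previous paragraph, its completion $\hat T_x$ kills $\mathcal I_x$. The induced map $A^J_{\mathfrak l_x}/\mathcal I_x\to\hat{\mathcal O}_{X,x}[[\hbar]]$ is a map of flat modules which is bijective modulo $\hbar$. It is therefore bijective. Hence $\ker T=\mathscr I$.

If $p:Z_x\to X$ is a local retraction, then $p^*(Tp^*)^{-1}$ is a right inverse of $T$. So $T$ identifies $\mathcal F[[\hbar]]/\mathscr I$ locally with $\mathcal O_X[[\hbar]]$. The product, the action and the transition maps are given by differential operators and have the required reductions. This proves part 2.

In the real case, combine the local operators $T$ with a partition of unity on $X$. The resulting global operator still reduces to restriction, and its completions still kill the ideals $\mathcal I_x$. So the same argument applies to it. After dividing it by $T(1)$, the unit is the constant function $1$. This proves part 1. ∎

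### 6.3 Proof of Theorem B

Let $\mathfrak h^0\subset\mathfrak g^*$ be the annihilator of $\mathfrak h$. The hypothesis says that $\mathfrak l=\mathfrak h\oplus\mathfrak h^0$ is a Lagrangian subalgebra of $\mathfrak d$. Put $A=A^J_{\mathfrak l}$. Theorem 3.2 and Proposition 6.1 give a module algebra $\mathcal Q=A/\mathcal I$ with reduction $\mathcal O(\mathfrak g/\mathfrak h)$.

Now apply Theorem 3.2 to $(\mathfrak g^*,\mathfrak l)$, and let $Q'$ be the quotient algebra. Lemma 2.2 also identifies $A$ with $(\mathcal D\otimes A_{\mathfrak l})^{\mathfrak d}$. As in Proposition 6.1, the map from this algebra to $(A_{\mathfrak g}\otimes Q')^{\mathfrak d}$ is surjective. Its kernel is a two-sided ideal $\mathcal I'\subset A$, and $A/\mathcal I'$ is flat with reduction $\mathcal O(\mathfrak g^*/\mathfrak h^0)$.

We have $\mathfrak d/\mathfrak l=\mathfrak g/\mathfrak h\oplus\mathfrak g^*/\mathfrak h^0$. So the $\mathfrak g$-orbit and the $\mathfrak g^*$-orbit meet transversally in one point. By (F2),
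$$A/(\mathcal I+\mathcal I')=(A/\mathcal I)\otimes_A(A/\mathcal I')=R.$$
Thus $\mathcal Q$ has a character $\epsilon$.

Put $F=U_\hbar(\mathfrak g)^*$. The map $\mathcal Q\to F$ sending $f$ to $u\mapsto\epsilon(uf)$ is an equivariant algebra homomorphism. Its reduction is the inclusion $\mathcal O(\mathfrak g/\mathfrak h)\subset U(\mathfrak g)^*$. It therefore embeds $\mathcal Q$ as a subalgebra with $\Delta\mathcal Q\subset\mathcal Q\otimes F$.

The closed right ideal $(\ker\epsilon)F$ is then a two-sided coideal. Since $U(\mathfrak g)^*$ is topologically free over $\mathcal O(\mathfrak g/\mathfrak h)$, (F2) shows that
$$F/(\ker\epsilon)F=R\otimes_{\mathcal Q}F$$
is flat, with reduction $U(\mathfrak h)^*$. Its continuous dual is the required subalgebra $B\subset U_\hbar(\mathfrak g)$. ∎

### 6.4 Proof of Corollary C

Let $\mathfrak a=\mathfrak u/[\mathfrak u,\mathfrak u]$, with zero bracket and cobracket, and put $\tilde{\mathfrak g}=\mathfrak g\oplus\mathfrak a$. The subalgebra $\tilde{\mathfrak u}=\{(x,-\bar x):x\in\mathfrak u\}$ contains $[\mathfrak u,\mathfrak u]$. Strong coisotropy of $\mathfrak u$ therefore makes $\tilde{\mathfrak u}$ coisotropic in $\tilde{\mathfrak g}$.

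The construction in §6.1 respects direct sums, so $U_\hbar(\tilde{\mathfrak g})=U_\hbar(\mathfrak g)\,\hat\otimes\,U(\mathfrak a)[[\hbar]]$. Let $\mathcal Q\subset U_\hbar(\tilde{\mathfrak g})^*$ be the algebra attached to $\tilde{\mathfrak u}$ in §6.3. Then $\mathfrak a$ acts on $\mathcal Q$ by derivations which commute with $U_\hbar(\mathfrak g)$. Its eigenspaces satisfy $\mathcal Q^\zeta\mathcal Q^{\zeta'}\subset\mathcal Q^{\zeta+\zeta'}$.

The classical action of $\mathfrak a$ is free, since $\mathfrak a\cap\tilde{\mathfrak u}=0$. Twisting it by $\zeta$ gives an isomorphic module, through multiplication by an exponential. So by (F1), $\mathcal Q^\zeta$ reduces to the classical eigenspace. Restriction to $U(\mathfrak g)$ identifies that eigenspace with $\mathcal O^\zeta$. Take $\mathcal O^\zeta_\hbar$ to be the image of $\mathcal Q^\zeta$ in $U_\hbar(\mathfrak g)^*$. ∎
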